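\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}

\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\loc}{{\rm loc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Co}{\mathcal{C}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The fractional Bernstein problem]{Entire fractional minimal graphs in dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that for all sufficiently small $s$ there is a non-affine entire $s$-minimal graph over $\R^7$, a dimension in which every classical entire minimal graph is a hyperplane. The graph is built from the minimizing cone recently found by Palatucci. The main tool is the non-linear and non-local ground state representation at the exponent $p=1$.
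\end{abstract}

\maketitle

\section{Introduction and main results}

The starting point of this paper is the recent work \cite{dPW,P} on minimizers of the fractional perimeter. For $0<s<1$ and subsets of $\R^d$ let
$$
L(A,B):=\int_A\int_B\frac{dY\,dX}{|X-Y|^{d+s}}\,,\qquad
\Per(E;\Omega):=L(E\cap\Omega,E^c)+L(E\setminus\Omega,\Omega\setminus E)\,.
$$
Following \cite{CRS}, a set $E$ is a \emph{minimizer in} a bounded open set $\Omega$ if $\Per(E;\Omega)$ is finite and cannot be lowered by changing $E$ inside $\Omega$. It is a \emph{minimizer} if this is so in every ball. The fractional Bernstein problem asks for which $n$ and $s$ a function $u:\R^n\to\R$ must be affine if its subgraph $\{(x,z):\ z<u(x)\}$ is a minimizer.

For the classical perimeter the answer is $n\leq7$ \cite{Sim,BDG}. Figalli and Valdinoci \cite{FV} showed that $u$ is affine whenever all minimizing cones in $\R^n$ are flat. This covers $n\leq2$ \cite{SV}, $n=3$ with $s$ small \cite{T}, and $n\leq7$ with $s$ close to one \cite{CV}. In the other direction, del Pino and Wei \cite{dPW} proved for every $s$ that the Simons cone in $\R^8$ is a minimizer (see also \cite{NP}) and constructed a non-affine graph over $\R^8$ which vanishes on this cone. These results leave open whether the classical range $n\leq7$ is valid for \emph{all} $s$. We show that it is not.

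Write $x=(x',x'')\in\R^{m_1}\times\R^{m_2}$ and $|x'|=r\cos\theta$, $|x''|=r\sin\theta$. D\'avila, del Pino and Wei \cite{DdPW} found that there is a unique $\theta_0\in(0,\pi/2)$ for which the \emph{Lawson cone}
$$
\Co:=\{\theta<\theta_0\}
$$
has zero fractional mean curvature. They also observed that for $m_1+m_2=7$ and small $s$ it is stable. Palatucci \cite{P} proved that \emph{one of the Lawson cones in $\R^7$ is a minimizer for all sufficiently small $s$}. We use only this statement, and nothing from its proof.

\begin{theorem}[\textbf{Failure of the Bernstein property in dimension seven}]\label{main}
There is an $s_0>0$ such that for every $0<s<s_0$ there is a non-affine function $u\in C^\infty(\R^7)$ whose subgraph is a minimizer in $\R^8$.
\end{theorem}

As in Simon's construction of classical minimal graphs \cite{Si}, we obtain $u$ by rescaling solutions of Dirichlet problems with large data. The difficulty is that the limit could take the values $\pm\infty$. The two sides of $\Co$ are not congruent, so no odd symmetry is available, and we do not assume any strict form of minimality. The difficulty is removed by the following theorem, whose proof is independent of \cite{P}.

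\begin{theorem}[\textbf{Generalized graphs are entire}]\label{entire}
There is an $s_1>0$ with the following property. Let $0<s<s_1$ and $m_1+m_2=7$, and assume that $\Co$ is a minimizer. Let $u:\R^7\to[-\infty,\infty]$ be a function of $|x'|$ and $|x''|$, non-decreasing in the first and non-increasing in the second variable, whose subgraph is a minimizer. If $u$ is bounded near the origin, then $u$ is finite and smooth in all of $\R^7$.
\end{theorem}

Our method comes from the sharp fractional Hardy inequalities of Frank and Seiringer \cite{FS1,FS2}. There a homogeneous solution $\omega$ of the Euler--Lagrange equation is used to write the deficit in the inequality as an integral of non-negative terms. For $p=1$ these terms come from the pairs of points which the function and $\omega$ order in opposite ways. The same identity underlies the non-local calibrations of Cabr\'e \cite{C} and Pagliari \cite{Pa}. We take for $\omega$ a homogeneous function whose level sets foliate the two sides of $\Co$ by minimizers, in the manner of Hardt and Simon \cite{HS}. We do not discard the remainder in the identity, but use it as the energy in a Caccioppoli inequality. This gives estimates which are uniform up to the singular line of $\Co\times\R$.

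For Liouville theorems near cylindrical cones in the classical setting, see \cite{ES}. More on the stability of Lawson cones can be found in \cite{GQWZ}.

Two questions remain. We do not know whether seven is the least dimension in which the Bernstein property fails for some $s$, nor do we know the largest admissible value of $s_0$.

\section{Proofs}

\subsection{A ground state representation for the perimeter}

We shall use the following known facts.
\begin{enumerate}
\item[(a)] \cite{CRS} A minimizer $E$ can be taken open, with $|E\cap B_r(X)|\geq cr^d$ for $X\in\overline E$ and $|B_r(X)\setminus E|\geq cr^d$ for $X\notin E$. Minimizers in balls exhausting $\R^d$ subconverge to a minimizer in $L^1_\loc$, and their boundaries converge locally in the Hausdorff sense. The \emph{blow-downs} of $E$, that is, the limits of $E/r$ as $r\to\infty$, are cones. Half-spaces are minimizers, and $E\times\R$ is a minimizer if and only if $E$ is.
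\item[(b)] \cite{CRS,BFV,FV} Near a smooth point of the boundary of the limit, the boundaries in (a) are eventually smooth and converge in $C^2$. At smooth boundary points $X$ one has ${\rm p.v.}\int(1_E(Y)-\frac12)|X-Y|^{-d-s}\,dY=0$.
\item[(c)] \cite{DSV} If $E_1\subset E_2$ are minimizers in a ball and $\partial E_1$ meets $\partial E_2$ in this ball, then $E_1=E_2$.
\item[(d)] \cite{CC} If $u:\R^n\to\R$ is bounded in $B_r$ and its subgraph is a minimizer in all bounded open subsets of $B_{2r}\times\R$, then $u\in C^\infty(B_r)$.
\end{enumerate}

If $E$ is a minimizer in $\Omega$ and $A\subset E\cap\Omega$, then $L(A,E^c)\leq L(A,E\setminus A)$, and the left side is finite. Let $E_1$, $E_2$ be minimizers in $\Omega$. Adding the inequalities for $E_1$ and $E_2^c$ we obtain
\begin{equation}\label{eq:cut}
L(A,E_2\setminus E_1)\leq L(A,(E_1\setminus E_2)\setminus A)
\qquad\text{for}\ A\subset(E_1\setminus E_2)\cap\Omega\,.
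\end{equation}
In particular, we have the \emph{comparison principle}: if $E_1\setminus E_2\subset\Omega$ and $|E_2\setminus E_1|>0$, then $E_1\subset E_2$.

The Euler--Lagrange equation for the ground state will be imposed in the following form.

\begin{assumption}\label{ass}
The function $\omega:\R^d\to\R$ is continuous, and for every $t\in\R$ the set $\{\omega=t\}$ has measure zero and $\{\omega>t\}$ is a minimizer.
\end{assumption}

Let $L_>(A,B)$ and $L_<(A,B)$ be the parts of the integral $L(A,B)$ in which $\omega(Y)>\omega(X)$ and $\omega(Y)<\omega(X)$, respectively. Here $X\in A$ and $Y\in B$.

\begin{proposition}\label{gsr}
Under Assumption \ref{ass}, let $\Omega$ be bounded, $\Per(F;\Omega)<\infty$ and $A\subset\Omega\setminus F$ with $L(A,A^c)<\infty$. Then
\begin{equation}\label{eq:gsr}
\Per(F\cup A;\Omega)-\Per(F;\Omega)=2L_>(A,F^c\setminus A)-2L_<(A,F)\,.
\end{equation}
In particular, if $F$ is a minimizer in $\Omega$, then
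\begin{equation}\label{eq:cacc}
L_<(A,F)\leq L_>(A,F^c\setminus A)\,.
\end{equation}
\end{proposition}

\begin{proof}
For $\eta>0$ let $E_i:=\{\omega>i\eta\}$ and $A_i:=A\cap E_i\setminus E_{i+1}$. We sum the inequalities $L(A_i,E_i^c)\leq L(A_i,E_i\setminus A_i)$ over the finitely many relevant $i$. The terms $L(A_i,A_j)$, $i\neq j$, are finite and cancel, so that
$$
\sum_iL(A_i,E_i^c\setminus A)\leq\sum_iL(A_i,E_i\setminus A)\,.
$$
By dominated convergence as $\eta\to0$ we get $L_<(A,A^c)\leq L_>(A,A^c)$. The same holds for $-\omega$, and hence $L_>(A,A^c)-L_<(A,A^c)=0$. Adding this to the left side of \eqref{eq:gsr}, which equals $L(A,F^c\setminus A)-L(A,F)$, proves the identity.
\end{proof}

\subsection{Minimizers close to the cone}

From now on $n=m_1+m_2=7$, and $\Co$ is assumed to be a minimizer. We put
$$
N:=(n+s)/2\,,\qquad\mu:=(n-2-s)/2\,.
$$
A subset of $\R^n$ or $\R^{n+1}$ is \emph{invariant} if it is preserved by $O(m_1)\times O(m_2)$. Interchanging $x'$ and $x''$ turns $\R^n\setminus\overline\Co$ into a Lawson cone, so everything below applies to both sides of $\Co$. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ denote bounds up to constant factors.

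\begin{lemma}\label{diff}
Let $d=n$ or $d=n+1$, and let $S$ be a compact set of values of $r$, respectively of $(r,z)$, with $r>0$. Let $E_1,E_2\subset\R^d$ be invariant minimizers which are sufficiently close to $\Co\times\R^{d-n}$ in $L^1_\loc$. Then over $S$ they have the form $\{\theta<\theta_i\}$ with smooth functions $\theta_i$. With $I(E_1,E_2):=\int_{E_1\setminus E_2}(1+|Y|)^{-d-s}\,dY$ one has on $S$
\begin{align}
\theta_1-\theta_2&\lesssim I(E_1,E_2)\,,\label{eq:upper}\\
\theta_1-\theta_2&\gtrsim I(E_1,E_2)\qquad\text{if}\ E_2\subset E_1\,.\label{eq:lower}
\end{align}
Moreover, $\|\theta_1-\theta_2\|_{C^\alpha(S)}\lesssim I(E_1,E_2)+I(E_2,E_1)$ for some $\alpha>0$.
\end{lemma}

\begin{proof}
The first assertion follows from (a) and (b). By covering and scaling we may assume that in $\mathcal Q=B_3\times(-3,3)$, $B_3\subset\R^{d-1}$, the set $E_i$ is the subgraph of a function $f_i$ with $\|f_i\|_{C^2}\leq1$. It suffices to prove the bounds for $\phi:=f_1-f_2$ in $B_1$. Subtracting the equations in (b) at the points $(\xi,f_i(\xi))$ we find for $|\xi|<5/2$
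\begin{equation}\label{eq:lin}
{\rm p.v.}\int_{B_3}(\phi(y)-\phi(\xi))K(\xi,y)\,dy+V(\xi)\phi(\xi)+g(\xi)=0\,.
\end{equation}
Here $|V|\lesssim1$ and, with $f_\lambda:=f_2+\lambda\phi$,
\begin{align*}
K(\xi,y)&=\int_0^1\left(|\xi-y|^2+|f_\lambda(\xi)-f_\lambda(y)|^2\right)^{-(d+s)/2}d\lambda\,,\\
g(\xi)&=\int_{\mathcal Q^c}\frac{1_{E_1}(Y)-1_{E_2}(Y)}{|(\xi,f_1(\xi))-Y|^{d+s}}\,dY\,.
\end{align*}
The kernel is symmetric, $K(\xi,\xi+h)\asymp|h|^{-d-s}$, and its odd part in $h$ is $O(|h|^{1-d-s})$. Hence the integral operator in \eqref{eq:lin} is bounded from $C^2$ to $L^\infty$. With $I:=I(E_1,E_2)$ we have $g\lesssim I$ and $\int\phi_+\lesssim I$.

To prove \eqref{eq:upper}, let $\xi_0$ maximize $(2-|\xi|)^{d-1}\phi(\xi)$ in $\overline{B_2}$. We may assume that $m:=\phi(\xi_0)>0$. With $\varrho:=(2-|\xi_0|)/2$ we have $\phi\leq2^{d-1}m$ in $B_\varrho(\xi_0)$. In this ball, therefore, a paraboloid $q=q_0+2^{d+1}m|\xi-\xi_0|^2/\varrho^2$ with $q_0\geq m$ touches $\phi$ from above at some $\xi_1\in B_{\varrho/2}(\xi_0)$. Equation \eqref{eq:lin} at $\xi_1$ gives
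$$
\int_{B_{\varrho/2}(\xi_1)}(q-\phi)K(\xi_1,y)\,dy\lesssim m\varrho^{-1-s}+\varrho^{-d-s}I\,.
$$
Restricting the integral to $B_{\epsilon\varrho}(\xi_1)$ we see that it is at least $cm(\epsilon\varrho)^{-1-s}-C(\epsilon\varrho)^{-d-s}I$. For a small fixed $\epsilon$ this yields $m\varrho^{d-1}\lesssim I$, as required.

To prove \eqref{eq:lower}, take a smooth $\beta$ with $1_{B_1}\leq\beta\leq1_{B_{3/2}}$ and the largest $m\geq0$ with $m\beta\leq\phi$. At a contact point in $\overline{B_{3/2}}$, equation \eqref{eq:lin} gives $\int(\phi-m\beta)K\,dy+g\lesssim m$. Thus $I\lesssim m$.

Finally, by \eqref{eq:upper}, both $|\phi|$ and $|V\phi+g|$ are locally bounded by a multiple of $I(E_1,E_2)+I(E_2,E_1)$. The last assertion is then the interior H\"older estimate for equations with bounded right side and a symmetric kernel comparable to that of a fractional Laplacian; see \cite{Co}.
\end{proof}

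Let $\nu$ be the exterior normal of $\Co$. The linearization of the equation in (b) at $\Co$, in terms of the normal displacement $h$, is the Jacobi equation \cite{DdPW}
\begin{equation}\label{eq:jacobi}
{\rm p.v.}\int_{\partial\Co}\frac{h(y)-h(x)\,\nu(x)\cdot\nu(y)}{|x-y|^{n+s}}\,d\mathcal H^{n-1}(y)=0\,.
\end{equation}
The next lemma is the only place in the proof of Theorem \ref{entire} where $s$ has to be small.

\begin{lemma}\label{roots}
There is an $s_1>0$ such that for $s<s_1$ there is a number $\zeta_0\in[0,1)\cup i(0,\infty)$ with the following property. Let $\psi$ be continuous on $(0,\infty)$ with $|\psi(r)|\lesssim r^{s-\epsilon}+r^{\epsilon-n}$ for some small $\epsilon>0$. If $h=r\psi(r)$ solves \eqref{eq:jacobi} in the sense of distributions, then $r^{\mu+1}\psi$ is a linear combination of $r^{\pm\zeta_0}$ (of $1$ and $\log r$ if $\zeta_0=0$).
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $a:=\cos\theta_0$ and $b:=\sin\theta_0$. Let $c_1,c_2$ be the first coordinates on $\Sph^{m_1-1}$ and $\Sph^{m_2-1}$, and let $\langle\cdot\rangle$ be the mean over the product of these spheres. Put
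$$
c:=a^2c_1+b^2c_2\,,\qquad U:=2\cosh\tau-2c\,,\qquad k(\tau):=\langle U^{-N}\rangle\,.
$$
Then $k\asymp|\tau|^{-2-s}$ near zero and $k\asymp e^{-N|\tau|}$ at infinity. For $v(t):=e^{(\mu+1)t}\psi(e^t)$, equation \eqref{eq:jacobi} becomes
$$
\mathcal Jv(t):={\rm p.v.}\int_\R(v(t+\tau)-v(t))k(\tau)\,d\tau+j(0)v(t)=0\,,
$$
where the symbol of $\mathcal J$ is
$$
j(\zeta):=\int_\R\left\langle\left(\cosh\zeta\tau-(b^2c_1+a^2c_2)\cosh\mu\tau\right)U^{-N}\right\rangle d\tau\,,\qquad|\re\zeta|<N\,.
$$
We have $k(\tau)=\sum_{i\geq0}k_ie^{-(N+i)|\tau|}$, where $k_i=\langle C_i^N(c)\rangle$ is the mean of a Gegenbauer polynomial. Since $N\geq(n-2)/2$, the kernels $C_i^N(x\cdot y)$ are positive definite on $\Sph^{n-1}$. As $k_i$ is their mean over $(\partial\Co\cap\Sph^{n-1})^2$, we get $k_i\geq0$. Also $k_0=1$. Now
$$
j(\zeta)=j(0)+\sum_{i\geq0}\frac{2k_i}{N+i}\,\frac{\zeta^2}{(N+i)^2-\zeta^2}\,,\qquad\sum_{i\geq0}\frac{k_i}{N+i}=\infty\,.
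$$
Thus $\im j(\zeta)\neq0$ unless $\zeta^2$ is real, and $j$ increases from $-\infty$ to $\infty$ as $\zeta^2$ runs through $(-\infty,N^2)$. So $j$ has exactly one zero $\zeta_0^2$ as a function of $\zeta^2$, and this zero is real and simple. Moreover, $|j(\zeta)|\to\infty$ as $|\im\zeta|\to\infty$.

After mollifying $v$, split it smoothly as $v_++v_-$, where $v_\pm$ vanishes near $\mp\infty$. The function $f:=\mathcal Jv_+=-\mathcal Jv_-$ and its derivatives are $O(e^{-N|t|})$. Since $|v|\lesssim e^{(N-\epsilon)|t|}$, the two-sided Laplace transforms satisfy $\hat v_\pm=\pm\hat f/j$ on the lines $\re\zeta=\pm(N-\epsilon')$ for small $\epsilon'$. By the inversion formula, $v(t)$ is the sum of the residues of $e^{\zeta t}\hat f(\zeta)/j(\zeta)$ between these lines. This gives the asserted form of $\psi$.

\emph{Step 2.} It remains to show that $j(1)>0$. By the divergence theorem, the equation in (b) for $\Co$ reads $\int_{\partial\Co}(y-x)\cdot\nu(y)\,|x-y|^{-n-s}=0$, that is,
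$$
\int_\R\left\langle(c_1-c_2)U^{-N}\right\rangle\cosh\mu\tau\,d\tau=0\,.
$$
Hence $b^2c_1+a^2c_2$ may be replaced by $c=\cosh\tau-U/2$ in the definition of $j$. Integrating the term with $U^{1-N}$ by parts and using $N-1=\mu+s$ we obtain
\begin{equation}\label{eq:j1}
j(1)=\frac s\mu\int_\R k\sinh\mu\tau\,\sinh\tau\,d\tau-\int_\R k\left(\cosh(\mu-1)\tau-\cosh\tau\right)d\tau\,.
\end{equation}
Let $s\to0$. Since $k\geq e^{-N|\tau|}$, the lower limit of the first term is at least $1/5$. By \cite{DdPW}, $\theta_0$ tends to the angle for which $\Co$ contains half of $\Sph^6$, and we now let $a,b$ refer to this angle. In the limit of the second integral we substitute $w=2\sinh(\tau/2)$ and use
$$
\frac{\cosh(3\tau/2)-\cosh\tau}{\cosh(\tau/2)}=1+w^2-2\sqrt{1+w^2/4}+\frac1{\sqrt{1+w^2/4}}\leq\frac58w^2+\frac5{128}w^4\,.
$$
With $\xi:=2-2c$ we have $U=w^2+\xi$, so this limit is at most $\frac16\langle\xi^{-2}\rangle+\frac1{64}\langle\xi^{-1}\rangle$. As $\frac16+\frac1{64}<\frac15$, it suffices to prove $\langle\xi^{-2}\rangle\leq1$.

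We may assume $m_1>m_2$. Write $\xi=\xi_1+2b^2(1-c_2)$ with $\xi_1:=2a^2(1-c_1)$. By Newton's theorem,
$$
\big\langle\xi_1^{1-m_1/2}\big\rangle=a^{2-m_1}\,,\qquad\big\langle(\xi_1+4b^2)^{1-m_1/2}\big\rangle=(1+b)^{2-m_1}\,.
$$
If $m_2=3$, then $5b^3-3b^5=1$, so $0.6<b<0.7$, and
$$
\langle\xi^{-2}\rangle=\frac1{4b^2}\Big\langle\frac1{\xi_1}-\frac1{\xi_1+4b^2}\Big\rangle=\frac1{2b(1-b^2)(1+b)}<0.9\,.
$$
If $m_2=2$, then $a^5=1/2$, so $a^3>0.65$ and $b>0.49$, and
$$
\langle\xi^{-2}\rangle=\Big\langle\frac{\xi_1+2b^2}{\xi_1^{3/2}(\xi_1+4b^2)^{3/2}}\Big\rangle\leq\frac4{6^{3/2}\,b\,a^3}<0.9\,.
$$
If $m_2=1$, then $15b-10b^3+3b^5=4$, so $1/4<b<1/3$, and $\langle\xi^{-2}\rangle=\frac12(a^{-4}+(1+b)^{-4})<0.9$.
\end{proof}

For the rest of the paper $s<s_1$. Let $E\neq\Co$ be an invariant minimizer in $\R^n$ with $E/r\to\Co$ as $r\to\infty$. For large $r$ it has the form $\{\theta<\theta_0-\psi_E(r)\}$. We put
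$$
W_E(r):=r^s\int_{E\triangle\Co}(r+|y|)^{-n-s}\,dy\,.
$$
This function is bounded and tends to zero at infinity. By Lemma \ref{diff}, $|\psi_E|\lesssim W_E$.

\begin{lemma}\label{blowdown}
Suppose that $r_i\to\infty$ and that, for some small $\epsilon>0$,
\begin{equation}\label{eq:growth}
W_E(\lambda r_i)\lesssim(\lambda^{s-\epsilon}+\lambda^{\epsilon-n})\,W_E(r_i)\qquad\text{for all}\ \lambda>0\,.
\end{equation}
Then a subsequence of $\psi_E(r_i\,\cdot)/W_E(r_i)$ converges locally uniformly on $(0,\infty)$ to a non-zero function of the form described in Lemma \ref{roots}.
\end{lemma}

\begin{proof}
Lemma \ref{diff} gives a limit $\psi$ with $|\psi|\lesssim r^{s-\epsilon}+r^{\epsilon-n}$. The function $(1+|y|)^{-n-s}/W_E(r_i)$ has integral one over $(E/r_i)\triangle\Co$. By \eqref{eq:growth}, the regions $|y|<1/\lambda$ and $|y|>\lambda$ contribute $O(\lambda^{-\epsilon})$ to this integral. Hence $\psi\not\equiv0$. Now divide \eqref{eq:lin}, written for $\Co$ and $E/r_i$, by $W_E(r_i)$. The same tail bound allows us to pass to the limit in $g$, and the $C^2$ convergence of the boundaries allows us to pass to the distributional limit in the other terms. Thus $r\psi$ solves the linearized equation \eqref{eq:jacobi}.
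\end{proof}

\subsection{The ground state}

By a \emph{leaf} we mean an invariant minimizer $P$ with $\emptyset\neq P\subsetneq\Co$. By (a) and (c), $P/r\to\Co$ as $r\to\infty$.

\begin{lemma}\label{leaves}
Leaves exist. If $P$ is a leaf, then $\overline{\lambda P}\subset P$ for $\lambda>1$. Moreover, $\psi_P\asymp W_P$ at infinity, and there is a $\gamma<\mu+2$ such that
\begin{equation}\label{eq:decay}
(r/R)^\gamma\lesssim W_P(R)/W_P(r)\lesssim(r/R)^2\qquad\text{for}\ 1\lesssim r\leq R\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $E_i$ be a minimizer in $B_1$ which coincides with $\Co\cap B_i$ outside $B_1$. By \eqref{eq:cut} any two such sets are nested, so $E_i$ is invariant. The comparison principle gives $E_i\subset\Co$, and then (c) gives $0\notin\overline{E_i}$. Any $L^1_\loc$ limit $E$ of the $E_i$ agrees with $\Co$ outside $B_1$ and satisfies $\Per(E;B_1)\leq\Per(\Co;B_1)$. So $E$ is a minimizer, and $E=\Co$ by (c). Thus $\dist(0,E_i)\to0$, and a subsequence of $E_i/\dist(0,E_i)$ converges to a leaf.

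Let $P$ be any leaf. Lemma \ref{diff} gives $\psi_P\asymp W_P$. Hence for large $r$ a fixed fraction of $W_P(r)$ comes from $r\leq|y|\leq2r$. Differentiating under the integral we find $\epsilon-n\leq rW_P'/W_P\leq s-\epsilon$ for large $r$. Therefore \eqref{eq:growth} holds for every sequence $r_i\to\infty$. The limits in Lemma \ref{blowdown} are non-negative. It follows that $\zeta_0\in[0,1)$ and that the limits are combinations of $r^{-\mu-1\pm\zeta_0}$ with non-negative coefficients. So for $\lambda>1$ all limit points of $\psi_P(\lambda r)/\psi_P(r)$ lie in
$$
[\lambda^{-\mu-1-\zeta_0},\lambda^{-\mu-1+\zeta_0}]\,.
$$
Since $\mu>2$, this proves \eqref{eq:decay}. It also shows that $\lambda P\setminus P$ is bounded and $|P\setminus\lambda P|>0$. The comparison principle and (c) give $\overline{\lambda P}\subset P$.
\end{proof}

\begin{lemma}\label{oneside}
An invariant minimizer $E\subset\R^n$ with $E/r\to\Co$ and $0\notin\overline E$ is a leaf.
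\end{lemma}

\begin{proof}
Suppose that $r^5W_E(r)$ is bounded, and let $P$ be a leaf. Since $\gamma<5$, for each $\lambda>0$ we have $\psi_E<\psi_{\lambda P}$ at infinity, so $\lambda P\subset E$ by comparison. Letting $\lambda\to0$ gives $\Co\subset E$, which contradicts $0\notin\overline E$.

So $r^5W_E(r)$ is unbounded. Let $r_i$ maximize $\min(r,i)^5\,W_E(r)$. Then $r_i\to\infty$ and \eqref{eq:growth} holds. The limit in Lemma \ref{blowdown} has a strict sign on some interval $[\lambda_0,\infty)$. Suppose that it is positive there. Put $E_i:=E/r_i$ and $A:=(E_i\setminus\Co)\cap B_{\lambda_0}$. For fixed $\lambda>2\lambda_0$ and large $i$, the set $E_i\setminus\Co$ does not meet $B_\lambda\setminus B_{\lambda_0}$. Hence, with constants independent of $\lambda$,
$$
L(A,\Co\setminus E_i)\gtrsim|A|\,W_E(r_i)\,,\qquad L(A,(E_i\setminus\Co)\setminus A)\lesssim\lambda^{-\epsilon}|A|\,W_E(r_i)\,.
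$$
For large $\lambda$, \eqref{eq:cut} forces $|A|=0$, and so $E\subset\Co$. If the sign were negative, the same argument would give $\Co\subset E$, which is impossible.
\end{proof}

Choose a leaf $P$ in $\Co$ and a leaf $\tilde P$ in $\R^n\setminus\overline\Co$. Our ground state is
\begin{equation}\label{eq:omega}
\omega(x):=\begin{cases}
\sup\{t>0:\ x\in tP\}&\text{if}\ x\in\Co\,,\\
0&\text{if}\ x\in\partial\Co\,,\\
-\sup\{t>0:\ x\in t\tilde P\}&\text{if}\ x\notin\overline\Co\,.
\end{cases}
\end{equation}
It is homogeneous of degree one. By Lemma \ref{leaves} it is continuous and $\{\omega>t\}=tP$ for $t>0$. Its level sets have measure zero by homogeneity. Regarded as a function of $X=(x,z)$, it satisfies Assumption \ref{ass} in $\R^{n+1}$.

We need bounds on the sets $G_J:=\{x\in\R^n:\ \omega(x)\in J\}$. Let $W:=W_P$.

\begin{lemma}\label{slab}
For intervals $J\subset[1/2,1]$ and $r\gtrsim1$,
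\begin{equation}\label{eq:slab1}
r^s\int_{G_J}(r+|y|)^{-n-s}\,dy\asymp|J|\,W(r)\,.
\end{equation}
For large $r$, the angular width of $G_J$ at radius $r$ is $\asymp|J|\,W(r)$. For $x\in G_{[1/2,1]}$ and $\lambda>0$,
\begin{equation}\label{eq:slab2}
|G_J\cap B_\lambda(x)|\lesssim|J|\,\lambda^{n-1}(|x|+\lambda)\,W(|x|+\lambda)\,.
\end{equation}
\end{lemma}

\begin{proof}
If $J$ has endpoints $t<t'$, the left side of \eqref{eq:slab1} is $W(r/t')-W(r/t)$. So we have to show that $w(r):=-rW'(r)\asymp W(r)$. Clearly $w\leq nW$. Letting $J$ shrink to the point $1$ we see that $r^{-s}w(r)$ is non-increasing. By \eqref{eq:decay}, for a large fixed $\lambda$,
$$
W(r)/2\leq W(r)-W(\lambda r)=\int_1^\lambda w(tr)\,\frac{dt}t\lesssim w(r)\,.
$$
The assertion about the width now follows from Lemma \ref{diff}, applied to $tP/r$ and $t'P/r$. For $\lambda\geq|x|/2$, \eqref{eq:slab2} follows from \eqref{eq:slab1}. For $\lambda<|x|/2$ and large $|x|$ it follows from the bound on the width. In the remaining case, note that on each ray from the origin the set $G_J$ is an interval whose length is at most $2|J|$ times its distance from the origin.
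\end{proof}

\subsection{Proof of Theorem \ref{main}}

We assume Theorem \ref{entire} for the moment. By \cite{P}, for all small $s$ we may choose $(m_1,m_2)$ such that $\Co$ is a minimizer. Let $\Omega:=\{|x'|<\cos\theta_0,\ |x''|<\sin\theta_0\}$. For $M\geq1$ let $F_M$ be a minimizer in $\mathcal D:=\Omega\times(-M,M)$ which outside $\mathcal D$ coincides with
$$
\{z\leq-M\}\cup\left(\Co\times(-M,M)\right).
$$
By comparison with the half-spaces $\{z<\pm M\}$, a minimizer in a taller cylinder with these exterior data is also a competitor in $\mathcal D$. Hence $F_M$ is a minimizer in all bounded open subsets of $\Omega\times\R$. As in Lemma \ref{leaves} it is invariant. By comparison with its vertical translates it is the subgraph of a function $u_M$ with $|u_M|\leq M$. By (d), $u_M$ is smooth in $\Omega$, and $\nabla u_M(0)=0$ by symmetry.

Next, $u_M$ is non-decreasing in $|x'|$. Indeed, let $*$ denote the reflection in $\{x'_1=\lambda\}$, $\lambda>0$. Let $A$ and $B$ be the parts of $F_M^*\setminus F_M$ and $F_M\setminus F_M^*$ in $\{x_1'>\lambda\}$. By the choice of $\Omega$ and of the exterior data, $A\subset\mathcal D\cap\mathcal D^*$ up to a null set. So \eqref{eq:cut} gives
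$$
L(A,A^*)+L(A,B)\leq L(A,B^*)\leq L(A,B)<\infty\,,
$$
and $|A|=0$. In the same way $u_M$ is non-increasing in $|x''|$.

We now apply \eqref{eq:cacc} with $A:=\{x\in\Co\cap\Omega,\ u_M(x)<z<M\}$. The points outside $F_M\cup A$ at which $\omega>0$ lie in $\{z\geq M\}$, while $(\Co\setminus\Omega)\times(-\infty,M)\subset F_M$. Therefore
$$
\int_{\Co\cap\Omega}(M-u_M(x))\int_{\{0<\omega<\omega(x)\}\setminus\Omega}\frac{dy}{|x-y|^{n+s}}\,dx\lesssim L(\mathcal D,\{z>M\})\lesssim M^{1-s}\,.
$$
The inner integral is positive, so $u_M/M\to1$ in measure in $\Co\cap\Omega$. Similarly $u_M/M\to-1$ in $\Omega\setminus\Co$. Thus the oscillation of $u_M$ in any ball $B_r$ tends to infinity. Since $\nabla u_M(0)=0$, there are $r_M\to0$ with
$$
\max_{\overline{B_{r_M}}}|u_M-u_M(0)|=r_M>0\,.
$$

By (a), along a sequence the subgraphs of $(u_M(r_M\,\cdot)-u_M(0))/r_M$ converge to a minimizer $F$. This set is the subgraph of a function $u:\R^7\to[-\infty,\infty]$, which inherits the symmetry and monotonicity of $u_M$ and satisfies $|u|\leq1$ in $B_1$. By Theorem \ref{entire}, $u$ is finite and smooth. By Hausdorff convergence, $\partial F$ contains the origin and a point with $|z|=1$, so $u$ is not constant. Being even, it is not affine. \qed

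\subsection{Proof of Theorem \ref{entire}}

Let $Q_Z:=\{|x|\leq Z,\ |z|\leq Z\}$. The heart of the matter is the following lemma, which carries a bound on $\omega$ from the regular part of $\Co\times\R$ to its singular line.

\begin{lemma}\label{key}
Let $\omega$ be given by \eqref{eq:omega}. There is a $\Lambda>1$ such that the following holds for every $0<\delta\leq1/8$ and all $Z\geq Z_0(\delta)$. Let $F\subset\R^{n+1}$ be an invariant minimizer such that
\begin{enumerate}
\item[(i)] $\omega\leq1$ on $Q_Z\setminus F$, and $\int_{\{\omega>1\}\setminus F}|Y|^{-n-1-s}\,dY\leq\delta Z^{-s}W(Z)$;
\item[(ii)] $\omega\leq1-3\delta$ on $(Q_Z\setminus F)\cap\{|x|\geq Z/\Lambda\}$.
\end{enumerate}
Then $\omega\leq1-\delta$ on $Q_{Z/8}\setminus F$.
\end{lemma}

\begin{proof}
We fix first a large radius $\rho_0$ and then a large $\Lambda$. Implicit constants do not depend on $\Lambda$, $\delta$, $Z$ or $F$. Put
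$$
\chi(z):=1-3\delta+48\,\delta z^2/Z^2\,,\qquad\sigma(x,z):=\omega(x)-\chi(z)\,,
$$
and let $H(\rho)$ be the maximum of $\sigma_+$ on $(Q_Z\setminus F)\cap\{|x|\geq\rho\}$, or zero if this set is empty. By (ii), $H(Z/\Lambda)=0$. We shall prove that
\begin{align}
H(\rho)&\leq H(2\rho)+\delta(\rho/Z)^{1/4}\qquad\text{for}\ \rho_0\leq\rho\leq Z/\Lambda\,,\label{eq:drop1}\\
H(0)&\leq H(2\rho_0)+\delta/2\,.\label{eq:drop2}
\end{align}
If $\Lambda$ is large, summing over dyadic $\rho$ gives $H(0)\leq\delta$. This proves the lemma, because $\chi\leq1-2\delta$ for $|z|\leq Z/8$.

Suppose that one of these inequalities fails. Let $\Delta:=\delta(\rho/Z)^{1/4}$ in the first case, and let $\rho:=\rho_0$, $\Delta:=\delta/2$ in the second. In both cases $\delta(\rho/Z)^{1/4}\leq\Delta\leq\delta$, and there is an $X_0=(x_0,z_0)\in Q_Z\setminus F$ with $\sigma(X_0)>H(2\rho)+\Delta$. Here $|x_0|<2\rho$, and in the first case $|x_0|\geq\rho$. Choose $\ell$ with $\Delta/2<\ell-H(2\rho)<2\Delta/3$ and put
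$$
A:=\{X\in Q_Z\setminus F:\ \sigma(X)>\ell\}\,.
$$
The sets $\{\omega>t\}$ are minimizers, so their perimeters are locally bounded uniformly in $t$. By the coarea formula $\sigma\in W^{s,1}_\loc$, and we may choose $\ell$ such that $L(A,A^c)<\infty$. We have $X_0\in A$, and on $A$
$$
|x|<2\rho\,,\qquad|z|<Z/4\,,\qquad1-3\delta<\omega\leq1\,.
$$
Let $D:=\Delta Z/(1000\,\delta)$. Then $D/\rho\geq10^{-3}(Z/\rho)^{3/4}$ is large. On subintervals of $[-Z,Z]$ of length $D$, the function $\chi$ varies by at most $\Delta/10$.

\emph{Step 1. Distant points.} For $X\in A$ let $\mathcal R_X$ be the set of $Y\notin F$ with $\omega(Y)>1-4\delta$ and $|X-Y|\geq D$. It is covered by $G_{(1-4\delta,1]}\times\R$ and $\{\omega>1\}\setminus F$. On the latter set $|X-Y|\gtrsim|Y|$. By \eqref{eq:slab1}, (i) and \eqref{eq:decay},
\begin{equation}\label{eq:far}
\int_{\mathcal R_X}\frac{dY}{|X-Y|^{n+1+s}}\lesssim\delta D^{-s}W(D)\lesssim\delta\Big(\frac\rho D\Big)^2\rho^{-s}W(\rho)\lesssim\Lambda^{-1}\Delta\rho^{-s}W(\rho)\,.
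\end{equation}

\emph{Step 2. The left side of \eqref{eq:cacc}.} Let $X=(x,z)\in A$. Consider the points $Y=(y,z')$ with
$$
2\rho\leq|y|\leq3\rho\,,\qquad|z'-z|\leq\rho\,,\qquad\omega(x)-\Delta/4<\omega(y)<\omega(x)\,.
$$
They satisfy $\sigma(Y)>\ell-\Delta/4-\Delta/10>H(2\rho)$, and so they belong to $F$. By Lemma \ref{slab} their measure is $\asymp\Delta\rho^{n+1}W(\rho)$. Hence
\begin{equation}\label{eq:left}
L_<(A,F)\gtrsim|A|\,\Delta\rho^{-s}W(\rho)\,.
\end{equation}

\emph{Step 3. The right side of \eqref{eq:cacc}.} Let $X=(x,z)\in A$ and $Y=(y,z')\notin F\cup A$ with $\omega(y)>\omega(x)$. For large $\Lambda$, \eqref{eq:far} shows that the pairs with $|X-Y|\geq D$ can be absorbed in \eqref{eq:left}. For the other pairs $Y\in Q_Z$, and therefore
$$
\ell+\chi(z)<\omega(x)<\omega(y)\leq\min\{\ell+\chi(z'),1\}\,.
$$
So both $x$ and $y$ lie in $G_J$ for an interval $J=J(z,z')\subset[1/2,1]$ with $|J|\lesssim\delta h/Z$, where $h:=|z-z'|$. Since both points are confined, their interaction is quadratic in $\delta/Z$. Indeed, for $|x|\asymp r$, \eqref{eq:slab2} and \eqref{eq:decay} give
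$$
\int_{G_J}\frac{dy}{(|x-y|+h)^{n+1+s}}\lesssim\frac{|J|\,(r+h)W(r+h)}{h^{2+s}}\lesssim\frac{|J|\,r^2W(r)}{h^{2+s}(r+h)}\,,
$$
and $|G_J\cap B_r|\lesssim|J|\,r^nW(r)$. We sum over dyadic $r$ with $1\lesssim r\lesssim\rho$. The pairs in question contribute at most a constant times
$$
\frac{\delta^2}Z\sum_rr^{n+2}W(r)^2\int_0^\infty\frac{dh}{h^s(r+h)}\lesssim\frac{\delta^2}Z\sum_rr^{n+2-s}W(r)^2\lesssim\frac{\delta^2}Z\rho^{n+2-s}W(\rho)^2\,.
$$
The last step uses \eqref{eq:decay} with $2\gamma<n+2-s$; this is why we needed $\zeta_0<1$. From \eqref{eq:cacc} and \eqref{eq:left} we conclude that
\begin{equation}\label{eq:small}
|A|\lesssim\frac{\delta^2\rho}{\Delta Z}\,\rho^{n+1}W(\rho)\,.
\end{equation}

\emph{Step 4. Proof of \eqref{eq:drop2}.} In this case \eqref{eq:small} gives $|A|\lesssim1/Z$. By continuity of $\omega$ we have $\sigma>\ell$ in a ball around $X_0$ whose radius does not depend on $Z$ or $F$. By (a), $|A|\geq c(\delta)>0$. This is a contradiction for large $Z$.

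\emph{Step 5. Proof of \eqref{eq:drop1}.} Let $E_2:=(F-(0,z_0))/\rho$. In $Q_{\Lambda/2}$ this set contains $(P/\rho)\times\R$, and it omits the point $(x_0/\rho,0)\in\Co\times\R$. By (a) and (c), it is as close to $\Co\times\R$ as we wish once $\rho_0$ and $\Lambda$ exceed fixed thresholds. The same is true of
$$
E_1:=\rho^{-1}\{\omega>\omega(x_0)-\Delta/10\}\subset\R^{n+1}\,.
$$
Since $X_0\notin F$, Lemma \ref{slab} gives $\theta_1-\theta_2\gtrsim\Delta W(\rho)$ at $(|x_0|/\rho,0)$. By \eqref{eq:upper},
$$
\Delta\rho^{-s}W(\rho)\lesssim\int_{\{\omega>\omega(x_0)-\Delta/10\}\setminus F}\frac{dY}{(\rho+|Y-X_0|)^{n+1+s}}\,.
$$
The part with $|Y-X_0|\geq D$ can be absorbed by \eqref{eq:far}. On the rest of the domain of integration $\sigma>\sigma(X_0)-\Delta/5>\ell$, so it lies in $A$. Thus $|A|\gtrsim\Delta\rho^{n+1}W(\rho)$. Together with \eqref{eq:small} this gives $\Delta^2\lesssim\delta^2\rho/Z$, that is, $Z/\rho\lesssim1$. This is a contradiction for large $\Lambda$.
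\end{proof}

\begin{proof}[Proof of Theorem \ref{entire}]
Let $F$ be the subgraph of $u$, and suppose that $P:=\{u=+\infty\}$ has positive measure. The downward translates of $F$ converge to $P\times\R$, so $P$ is a minimizer. By the monotonicity of $u$, every blow-down of $P$ has the form $\{\theta<\theta_1\}$, and hence equals $\Co$ by (c). Since $0\notin\overline P$, Lemma \ref{oneside} shows that $P$ is a leaf. We use this leaf in the definition \eqref{eq:omega} of $\omega$. As $F\supset P\times\R$ and $\partial F\neq\emptyset$, (a) and (c) give $F/Z\to\Co\times\R$ as $Z\to\infty$.

\emph{Step 1.} We claim that for every $\lambda>1$ and all large $Z$,
\begin{equation}\label{eq:outer}
\overline F\cap Q_{\lambda Z}\cap\{|x|\geq Z/\lambda\}\subset\Co\times\R\,.
\end{equation}
Let $I_Z:=I(F/Z,(P/Z)\times\R)$. By \eqref{eq:upper} and $\psi_P\asymp W$, it suffices to show that $I_Z/W(Z)\to0$. Suppose that this ratio is bounded below along a sequence. By \eqref{eq:lower} and Lemma \ref{slab}, hypothesis (ii) of Lemma \ref{key} then holds along this sequence with a fixed $\delta>0$. Hypothesis (i) holds because $\{\omega>1\}\subset F$. The lemma gives $((1-\delta)P)\times\R\subset F$, that is, $u=+\infty$ on $(1-\delta)P$. This is impossible, since $(1-\delta)P$ is strictly larger than $P$.

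\emph{Step 2.} We obtain a contradiction from Lemma \ref{key} on the other side of the cone, that is, with $-\omega$ and $\tilde W:=W_{\tilde P}$ in place of $\omega$ and $W$. Let
$$
T(R):=\max_{\overline F\cap Q_R}(-\omega)\,.
$$
Since $u$ is bounded below near the origin, $T(R)>0$ for large $R$. Since $F/R\to\Co\times\R$, we have $T(R)/R\to0$. Let $R_i$ maximize $T(R)/R$ on $[i,\infty)$. Then
\begin{equation}\label{eq:doubling}
T(\lambda R_i)\leq\lambda T(R_i)\qquad\text{for all}\ \lambda\geq1\,.
\end{equation}
Let $(x_i,z_i)$ be a point at which $T(R_i)$ is attained. By \eqref{eq:outer}, $|x_i|/R_i\to0$. With $\eta\in(0,1/8)$ to be chosen, put
$$
t_i:=\tfrac98T(R_i)\,,\qquad Z_i:=\eta R_i/t_i\,,\qquad F_i:=t_i^{-1}\left((\R^{n+1}\setminus\overline F)-(0,z_i)\right).
$$
Then $Z_i\to\infty$. We check the hypotheses of Lemma \ref{key} for $F_i$, $Z_i$ and $\delta=1/8$. Hypothesis (ii) follows from \eqref{eq:outer}. By \eqref{eq:doubling}, the set $\{-\omega>1\}\setminus F_i$ does not meet $Q_{Z_i/(8\eta)}$, which gives the first half of (i). Also by \eqref{eq:doubling}, for $\lambda\geq1$ the part of this set in $Q_{\lambda Z_i/\eta}$ lies in $\{0<-\omega\leq2\lambda\}$. By scaling, this part has measure $\lesssim(\lambda Z_i/\eta)^{n+1}\tilde W(Z_i/\eta)$. Summing over dyadic $\lambda$ and using \eqref{eq:decay} we find
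$$
\int_{\{-\omega>1\}\setminus F_i}|Y|^{-n-1-s}\,dY\lesssim(Z_i/\eta)^{-s}\,\tilde W(Z_i/\eta)\lesssim\eta^2Z_i^{-s}\,\tilde W(Z_i)\,.
$$
So (i) holds if $\eta$ is small. The lemma gives $-\omega\leq7/8$ on $Q_{Z_i/8}\setminus F_i$. But for large $i$ this set contains the point $(x_i/t_i,0)$, at which $-\omega=8/9$.

\emph{Step 3.} This contradiction shows that $u<+\infty$ almost everywhere. Replacing $u$ by $-u$ and interchanging $x'$ and $x''$, we also get $u>-\infty$ almost everywhere. If $u$ were essentially unbounded in some ball $B_R$, the density estimates in (a) would give $|\{|u|>t\}\cap B_{R+1}|\geq c>0$ for all $t$, which is impossible. Hence $u$ is locally bounded, and it is smooth by (d).
\end{proof}

\end{document}
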